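\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{ThmA}{Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\li}{li}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Spectral gap for contact hyperbolic flows in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Dolgopyat's estimate for the transfer operators of a contact hyperbolic flow, in any dimension and for every H\"older potential. No pinching is assumed, and no regularity of the invariant laminations. The only hypothesis is that the hyperbolic set is not locally contained in a smooth hypersurface of a stable or unstable manifold, which is automatic for Anosov flows. It follows that every Gibbs measure of a contact Anosov flow mixes exponentially, and that the prime geodesic theorem holds with a power saving on every closed negatively curved manifold. For convex obstacles satisfying the same hypothesis, the dynamical zeta function continues beyond the pressure line. The main new ingredient shows that long orbits regain bounded distortion at a positive rate, although distortion is unbounded in general.
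\end{abstract}

\maketitle

\section{Introduction}

\head{Convex obstacles and the pressure bound.}
Let $\cO_1,\dots,\cO_J\subset\R^{d+1}$, $J\ge3$, be disjoint compact convex bodies whose boundaries are smooth and have positive definite second fundamental form. Assume Ikawa's condition: none of them meets the convex hull of two others. The scattering resonances of the exterior Dirichlet problem are studied through the series
\begin{equation}\label{Z}
Z(z)=\sum_{\gamma}\sum_{j\ge1}(-1)^{jm_\gamma}\,T_\gamma\,e^{-jzT_\gamma}\,|\det(I-P_\gamma^j)|^{-1/2}.
\end{equation}
Here $\gamma$ runs over the oriented primitive periodic rays, $T_\gamma$ is the length, $m_\gamma$ the number of reflections and $P_\gamma$ the linearized Poincar\'e map. The abscissa of absolute convergence $z_0$ is a topological pressure. When $z_0<0$, there is no high-frequency resonance $\lambda$ with $\im\lambda>z_0+\varepsilon$ \cite{Ik88,NZ09}.

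In the plane this bound has been improved in two ways. Petkov and Stoyanov \cite{PeS10} crossed the line $z_0$, as Naud \cite{Na05} had done for hyperbolic surfaces. Vacossin \cite{Va22} obtained a gap whatever the sign of $z_0$, using the fractal uncertainty principle of \cite{BD18}. Both proofs use that the stable and unstable laminations are at least $C^1$, and that a single Jacobian measures the expansion. Vacossin lists these two facts among the reasons why his argument is confined to dimension two. A fractal uncertainty principle is now available in higher dimension \cite{Co25}, and an anisotropic baker's map is treated in \cite{JZZ26}. But for a general nonlinear system the laminations are only H\"older, and the expansion rates can differ arbitrarily.

This paper removes both requirements from the estimate on transfer operators which underlies the first improvement. The same two requirements have been the obstacle to exponential error terms on closed manifolds, and we state that case first.

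\begin{ThmA}\label{A}
Let $\varphi^t$ be a smooth contact Anosov flow on a closed connected manifold of any dimension, for instance the geodesic flow of a metric of negative sectional curvature.
\begin{enumerate}
\item Let $\nu$ be the equilibrium state of a H\"older potential, and let $\kappa\in(0,1)$. There are $C,c>0$ such that, for all $u,v\in C^\kappa$ and $t\ge0$,
\[
\Big|\int (u\circ\varphi^t)\,v\,d\nu-\int u\,d\nu\int v\,d\nu\Big|\le Ce^{-ct}\|u\|_{C^\kappa}\|v\|_{C^\kappa}.
\]
\item Let $h$ be the topological entropy. For some $\varepsilon>0$, the number of primitive closed orbits of period at most $T$ is $\li(e^{hT})+O(e^{(h-\varepsilon)T})$.
\end{enumerate}
\end{ThmA}

For obstacles, the trapped set is a Cantor set transversally to the flow. We need it to occupy all the transversal directions, in the sense of condition (ND) of Section \ref{main}. Appendix \ref{app} gives a criterion for (ND) in terms of one periodic ray and one homoclinic ray, and shows that it holds for a $C^\infty$-dense set of configurations.

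\begin{ThmA}\label{B}
Assume that the trapped set of $\cO_1,\dots,\cO_J$ satisfies \textup{(ND)}. Then, for some $\varepsilon>0$, the series $Z$ continues holomorphically to $\{\re z>z_0-\varepsilon\}$, with polynomial growth in $\im z$. Both conclusions of Theorem \ref{A} also hold for the billiard flow on the trapped set.
\end{ThmA}

\head{Earlier work.}
The leading term in Theorem \ref{A}(2) is due to Margulis \cite{Ma69}. Dolgopyat \cite{Do98} introduced the estimate that we prove, for Anosov flows with $C^1$ foliations, and obtained (1) on negatively curved surfaces. Pollicott and Sharp \cite{PoS98} deduced (2) on surfaces. Liverani \cite{Li04} proved exponential mixing of all contact Anosov flows for the Liouville measure. Giulietti, Liverani and Pollicott \cite{GLP13} proved (2) when the curvature is strictly $\frac19$-pinched. Tsujii and Zhang \cite{TZ23} settled (1) for smooth mixing Anosov flows in dimension three.

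The closest results are those of Stoyanov. He treated planar open billiards \cite{St01}, and higher-dimensional basic sets and open billiards under regularity or pinching conditions \cite{St11,St12}. He announced the statement of Theorem \ref{A} in \cite{St13}. The published account \cite{St23} assumes that the Gibbs measure has a Pesin set with exponentially small tails, a property studied in \cite{GS19}. We use no Pesin theory and make no assumption on the Gibbs measure.

\head{A model example.}
Consider the contraction $X(q_1,q_2)=\big(q_1/3,\,(q_2+q_1^2)/100\big)$ and the function $g(q)=q_2$. Then
\[
g\circ X^n=100^{-n}q_2+c_n9^{-n}q_1^2,\qquad c_n\to c>0 .
\]
The gradient has size $100^{-n}$ on $\{q_1=0\}$ and $9^{-n}$ elsewhere, so distortion is unbounded. This cannot happen in one variable. However, the normalized functions converge to a multiple of $q_1^2$, whose gradient is of order one on an open set close to $\{q_1=0\}$. If further contractions are chosen at random, they enter that open set with a probability bounded from below, and distortion is then bounded again. We show that this picture is general.

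\head{Sketch of proof.}
Cancellation at frequency $k$ comes from words $w$ across which the past and the future interact with strength about $1/k$.
\begin{itemize}
\item Up to a quadratic error, this interaction is a mixed difference of the generating function $S_w$. That function is smooth even though the laminations are not. Its mixed Hessian $B_w$ is the matrix which replaces the inverse unstable Jacobian.
\item At a given point, $B_w$ decays at a bounded exponential rate as $w$ grows. Its $C^r$ norm would decay much faster if its jets were negligible. So, starting from a word with bounded distortion, the jets are comparable with the $C^r$ norm a positive fraction of the time.
\item At each such time, a continuation of bounded length restores bounded distortion. Hence, outside an exponentially unlikely set of orbits, many words at level $1/k$ have bounded distortion.
\item These words suffice to run an $L^2$ iteration.
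\end{itemize}
The iteration is Dolgopyat's \cite{Do98}. The use of dynamically defined scales and of recurrence to a good set follows \cite{St23,TZ23}. Playing a large number of derivatives against the expansion rates is an idea of Yomdin \cite{Yo87}.

\head{Restrictions.}
Our results concern transfer operators and zeta functions. We do not carry out the passage to the resolvent of the Laplacian made in \cite{PeS10}, and we do not prove the higher-dimensional version of the theorem of \cite{Va22}. Hyperbolic sets which fail (ND) are not covered in general. The constants come from compactness arguments and are not explicit.

\head{Plan of the paper.}
Section \ref{main} states the main theorem and deduces Theorems \ref{A} and \ref{B}. Section \ref{prelim} introduces the generating functions. Section \ref{regular} proves the recurrence of bounded distortion. Section \ref{cancel} completes the proof.

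\section{Main theorem and applications}\label{main}

\subsection{The setting}
Let $\varphi^t$ be the Reeb flow of a $C^\infty$ contact form $\alpha$ in dimension $2d+1$. Let $K$ be a compact, locally maximal, transitive hyperbolic set which is not a single closed orbit. The strong stable and unstable manifolds have dimension $d$. We also allow $K$ to be the trapped set of the billiard flow outside $\cO_1,\dots,\cO_J$. We assume:
\begin{itemize}
\item[(ND)] There is an integer $r_0\ge1$ such that, if $W$ is a local strong stable or unstable manifold of a point of $K$, no nonempty relatively open subset of $K\cap W$ lies in a $C^{r_0}$ hypersurface of $W$.
\end{itemize}
This holds for Anosov flows, since then $K\cap W=W$. It also holds when $d=1$.

Fix a Markov family of small proper rectangles \cite{Bo73}. For billiards we use the refined coding by reflections \cite{Mo91}. This gives a subshift of finite type $(\Sigma,\sigma)$. After inducing on a cyclic class if necessary, it is mixing. The return time is cohomologous to a H\"older function $\tau$ on the one-sided shift $\Sigma^+$ \cite[Chapter 1]{PP90}.

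For $\vartheta\in(0,1)$, let $|g|_\vartheta$ be the least constant such that $|g(x)-g(x')|\le|g|_\vartheta\vartheta^n$ whenever $x,x'\in\Sigma^+$ share their first $n$ letters. Set
\[
\|g\|_{(k)}=\|g\|_\infty+|g|_\vartheta/|k|,\qquad \cL_f\,g(x)=\sum_{\sigma y=x}e^{f(y)}g(y).
\]

\begin{thm}\label{1}
Assume \textup{(ND)}. Let $f$ be real with zero pressure, and let $|f|_\vartheta$ and $|\tau|_\vartheta$ be finite. For every $\varepsilon>0$ there are $C,k_0,\delta>0$ and $\rho<1$ such that
\[
\|\cL_{f+z\tau}^{\,n}\,g\|_{(k)}\le C|k|^{\varepsilon}\rho^n\|g\|_{(k)}
\]
for all $n\ge1$, all $g$, and all $z$ with $|\re z|\le\delta$ and $k=\im z$ satisfying $|k|\ge k_0$.
\end{thm}

\subsection{Applications of the theorem}
The passage from Theorem \ref{1} to Theorems \ref{A} and \ref{B} is standard. We recall the facts used.

First, $e^{ik\tau}$ is not cohomologous to a constant for any real $k\ne0$. Otherwise the same would hold for all multiples of $k$, contradicting Theorem \ref{1}. Hence $\cL_{f+ik\tau}$ has spectral radius less than $1$ for every $k\neq0$ \cite[Chapter 4]{PP90}. Together with the estimate of Theorem \ref{1}, this implies exponential mixing of the corresponding equilibrium state for H\"older observables \cite{Do98}; see also \cite{St11}.

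Second, Ruelle's comparison of periodic sums with powers of the transfer operator \cite{PoS98,Na05} turns Theorem \ref{1} into
\begin{equation}\label{per}
\Big|\sum_{\sigma^nx=x}e^{f_n(x)+z\tau_n(x)}\Big|\le C|k|^2\rho_1^n,\qquad \rho_1<1,
\end{equation}
possibly for a smaller $\delta$. Here $f_n,\tau_n$ are Birkhoff sums. For $f=-h\tau$, the zeta function of the flow therefore has a strip around $\re z=h$ with no zero and no pole other than $h$, in which its logarithmic derivative grows polynomially. Contour integration gives the orbit count \cite{PoS98}. A contact Anosov flow preserves volume and is thus transitive, so Theorem \ref{A} follows.

For obstacles, let $f$ be cohomologous to $-z_0\tau-\frac12\log J^u$, where $J^u$ is the unstable Jacobian. Its pressure is zero. Along periodic rays, $|\det(I-P_\gamma^j)|=(J^u_\gamma)^j(1+O(e^{-cjT_\gamma}))$. So, up to a series converging absolutely in a larger half-plane, $Z(z)$ is minus the derivative of
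\[
\sum_{n\ge1}\frac{(-1)^n}n\sum_{\sigma^nx=x}e^{f_n(x)-(z-z_0)\tau_n(x)}.
\]
For large $|\im z|$ we use \eqref{per}. On the line $\re z=z_0$, the operator $-\cL_{f-(z-z_0)\tau}$ never has the eigenvalue $1$, because the shift is mixing and by the first fact above. The function therefore continues across each point of that line \cite[Chapter 5]{PP90}. This proves Theorem \ref{B}.

\begin{rem}
Since $f$ is arbitrary, it is enough that (ND) hold inside an invariant contact submanifold containing $K$. Three balls in $\R^3$ are covered in this way.
\end{rem}

\section{Preliminaries}\label{prelim}

\subsection{Gibbs measures}
Adding a coboundary to $f$, we assume that $\cL:=\cL_f$ satisfies $\cL1=1$. Let $\mu$ be the Gibbs measure, on $\Sigma^+$ or on $\Sigma$. We use three standard facts \cite[Chapters 2--4]{PP90}.
\begin{itemize}
\item[(G1)] Given all the letters on one side of some time, each admissible choice of the $m$ adjacent letters has conditional probability at least $e^{-Cm}$. This holds in both time directions.
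\item[(G2)] $\|\cL^ng-\int g\,d\mu\|_\infty\le C\rho_0^n(\|g\|_\infty+|g|_\vartheta)$ for some $\rho_0<1$.
\item[(G3)] For $|\re z|\le1$ and $|k|=|\im z|\ge1$, we have $\|\cL^n_{f+z\tau}g\|_\infty\le e^{C|\re z|n}\|g\|_\infty$ and
$|\cL^n_{f+z\tau}g|_\vartheta\le Ce^{C|\re z|n}(|k|\,\|g\|_\infty+\vartheta^n|g|_\vartheta)$.
\end{itemize}
By (G3), it suffices to prove Theorem \ref{1} for a fixed power of $\sigma$.

\subsection{Generating functions}

\begin{lem}\label{cross}
After replacing $\sigma$ by a power, there are a closed ball $\B\subset\R^d$ centred at $0$, coordinates $(q,p)\in\B\times\B$ on a transversal attached to each letter, and smooth functions $S_e$ on $\B\times\B$ attached to the transitions $e$, with the following properties. Write $Q_e=\partial_pS_e(p,q)$ and $P_e=\partial_qS_e(p,q)$.
\begin{enumerate}
\item $Q_e$ and $P_e$ take values in $\frac12\B$. Each of the four blocks of the Hessian of $S_e$ has norm at most $\frac14$, and $\partial_qQ_e$ is invertible.
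\item The Poincar\'e map sends $(q,p)$ to $(q',p')$ if and only if $q=Q_e(p,q')$ and $p'=P_e(p,q')$.
\item If $(q_t,p_t)_{t\in\Z}$ is the orbit coded by $x\in\Sigma$, then $\tau$ is cohomologous to
$\tilde\tau(x)=S_{x_0x_1}(p_0,q_1)-p_0\cdot q_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Through a point of each rectangle, take a transversal disc of fixed size. The unstable and stable spaces at this point are transverse Lagrangians for $d\alpha$. We can therefore choose Darboux coordinates, with uniform bounds, in which they are $\{p=0\}$ and $\{q=0\}$. Sliding the rectangles along the flow onto these discs changes the return time by a coboundary.

Take $\B$ small, the rectangles much smaller, and then a power of $\sigma$ for which each step lasts a long time. By the graph transform \cite[\S6.2]{KH95}, each disc $\B\times\{p\}$ is stretched across the next box, along a graph $C^1$-close to an unstable manifold. The symmetric statement holds for the inverse map. This defines $Q_e,P_e$ satisfying (2) and the bounds in (1). The matrix $\partial_qQ_e$ is invertible because the Poincar\'e map $F$ is a diffeomorphism.

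On the two discs, $\alpha=p\cdot dq+d\chi$ and $\alpha=p'\cdot dq'+d\chi'$. The transit time $T$ satisfies $F^*\alpha=\alpha+dT$. Hence $S_e=T+p\cdot q+\chi-\chi'\circ F$ satisfies $dS_e=q\cdot dp+p'\cdot dq'$, and (3) follows. For billiards, the discs lie in the cotangent bundle of the boundary, and the same identity holds for the canonical one-form and the flight time.
\end{proof}

Let $w=w_0\dots w_n$ be an admissible word, $|w|=n\ge1$, and $e_j=w_jw_{j+1}$. The \emph{orbit with itinerary $w$ and data $(p,q)$} is the solution of
\[
q_j=Q_{e_j}(p_j,q_{j+1}),\qquad p_{j+1}=P_{e_j}(p_j,q_{j+1}),\qquad p_0=p,\quad q_n=q .
\]
This system is a $\frac12$-contraction in the supremum norm, so the solution exists and is unique. The same is true for half-infinite itineraries, with one datum, and for two-sided ones, with none. By the implicit function theorem, the derivatives of each order of $q_j,p_j$ with respect to the data are bounded independently of $w$ and $j$. The first derivative of each unknown with respect to either datum has norm at most
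\[
\theta:=1/3 .
\]
If two itineraries agree on $[t-j,t+j]$, the two orbits differ by $O(2^{-j})$ at time $t$, whatever the data.

Put $Q_w(p,q)=q_0$, $P_w(p,q)=p_n$ and
\[
S_w(p,q)=\sum_{0\le j<n}S_{e_j}(p_j,q_{j+1})-\sum_{0<j<n}p_j\cdot q_j .
\]
This expression is stationary in the intermediate variables, so $\partial_pS_w=Q_w$ and $\partial_qS_w=P_w$. Our main object is the $d\times d$ matrix
\[
B_w=\partial_qQ_w=(\partial_pP_w)^{\mathsf T}.
\]
We write $|\cdot|$ for the operator norm.

\begin{lem}\label{comp}
There are $\Lambda>1$ and constants $C_j$ with the following property. If $w'$ extends $w$ by $m$ letters on the right, then
\begin{equation}\label{right}
B_{w'}(p,q)=B_w\big(p,X(p,q)\big)\,\partial_qX(p,q),
\end{equation}
where $X$ is the $q$-coordinate, at the end of $w$, of the orbit with itinerary $w'$. Moreover
\[
|\partial_qX|\le\theta^m,\qquad |(\partial_qX)^{-1}|\le\Lambda^m,\qquad |\partial_q^jX|\le C_j\theta^m\quad(j\ge1).
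\]
If $w'$ extends $w$ by $m$ letters on the left, then
\begin{equation}\label{left}
B_{w'}(p,q)=\partial_pY(p,q)^{\mathsf T}\,B_w\big(Y(p,q),q\big),
\end{equation}
where $Y$ is the $p$-coordinate at the beginning of $w$ and satisfies the same bounds in $p$. Finally, $\Lambda^{-|w|}\le|B_w|\le\theta^{|w|}$.
\end{lem}

\begin{proof}
Differentiating $Q_{w'}(p,q)=Q_w(p,X(p,q))$ gives \eqref{right}. For $m=1$, with $e$ the added transition,
\[
\partial_qX=(I-\partial_pQ_e\,\partial_qP_w)^{-1}\partial_qQ_e .
\]
This matrix has norm at most $\theta$ and a uniformly bounded inverse. In general, $X(p,\cdot)$ is a composition of $m$ such maps, each with bounded derivatives of all orders. The chain rule and induction on $j$ give $|\partial_q^jX|\le C_j\theta^m$. The left extension is symmetric. The last claim follows from \eqref{right}, after increasing $\Lambda$.
\end{proof}

\subsection{The temporal distance}
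Let $[w]\subset\Sigma^+$ be the cylinder of $w$. If $a$ is a left-infinite word, let $a_j$ denote its last $j$ letters. For $x,x'\in[w]$ and pasts $a,a'$ which may precede $w$, set
\[
\Delta_w(a,a';x,x')=\sum_{j\ge1}\big[\tau(a_jx)-\tau(a_jx')-\tau(a'_jx)+\tau(a'_jx')\big],\qquad D(w)=\max|\Delta_w| .
\]
Define also
\[
\Xi_w(p,q)=S_w(p,q)-S_w(p,0)-S_w(0,q)+S_w(0,0).
\]

\begin{lem}\label{temporal}
Let $n=|w|$ and $N_0=\sup|B_w|$. There are points $y_a\in\B$ depending only on $(a,w)$, and $z_x\in\B$ depending only on $(w,x)$, such that
\[
\Delta_w(a,a';x,x')=\Xi_w(y_a,z_x)-\Xi_w(y_a,z_{x'})-\Xi_w(y_{a'},z_x)+\Xi_w(y_{a'},z_{x'})+O(N_0^2).
\]
They lie within $O(N_0)$ of the coordinates $p_0$ and $q_n$ of the orbit $ax$.
\end{lem}

\begin{proof}
The number $\Delta_w$ is the alternating sum of $\tau\circ\sigma^t$ over the four sequences $ax,ax',a'x,a'x'$, summed over all $t\in\Z$. A H\"older coboundary contributes zero, so we may replace $\tau$ by $\tilde\tau$.

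The orbits with past $a$ form a graph $p_t=\nabla U_t(q_t)$ at each time $t\le0$, since a uniform limit of gradients is a gradient. Along these orbits,
\[
U_{t+1}(q_{t+1})-U_t(q_t)=S_{e_t}(p_t,q_{t+1})-p_t\cdot q_t+\text{const},
\]
as one checks by differentiating. In the same way, the orbits which follow $x$ from time $n$ on form graphs $q_t=\nabla V_t(p_t)$, and along them
\[
\big(V_t(p_t)-p_t\cdot q_t\big)-\big(V_{t+1}(p_{t+1})-p_{t+1}\cdot q_{t+1}\big)=S_{e_t}(p_t,q_{t+1})-p_t\cdot q_t+\text{const}.
\]
By telescoping, $\Delta_w$ is the alternating sum over the four sequences of
\begin{equation}\label{crit}
U_0(q_0)-p_0\cdot q_0+S_w(p_0,q_n)-p_n\cdot q_n+V_n(p_n).
\end{equation}
The orbit is the critical point of \eqref{crit} in $(q_0,p_0,q_n,p_n)$.

Now replace $S_w$ by $S_w-(1-\xi)\Xi_w$, with $0\le\xi\le1$. The equations for the critical point remain a $\frac23$-contraction of $\B^4$. Since $|\nabla\Xi_w|\le CN_0$, the critical point moves by $O(N_0)$ as $\xi$ varies. At $\xi=0$ the function is a sum of a function of $(q_0,p_0)$ and a function of $(q_n,p_n)$. Call $y_a,z_x$ the critical values of $p_0,q_n$ at $\xi=0$. The alternating sum of the critical values vanishes there. The $\xi$-derivative of the critical value is $\Xi_w$ evaluated at the critical point, which is $\Xi_w(y_a,z_x)+O(N_0^2)$. Integrating in $\xi$ proves the lemma.
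\end{proof}

We set $N(w)=C_0\sup|B_w|$, with $C_0\ge1$ so large that $D(w)\le N(w)$ for all $w$. By Lemma \ref{comp},
\begin{equation}\label{mono}
N(w')\le\theta^mN(w)\quad\text{if $w'$ extends $w$ by $m$ letters in total, on either side.}
\end{equation}

We now normalize $\tau$. For each letter $i$, fix a past $a(i)$ which may precede it and a sequence $\bar x(i)$ beginning with $i$. Let
\[
v(x)=\sum_{j\ge1}\big[\tau(a(x_0)_j\,x)-\tau(a(x_0)_j\,\bar x(x_0))\big],
\]
and replace $\tau$ by $\tau+v-v\circ\sigma$. This conjugates $\cL_{f+z\tau}$ by $e^{zv}$, which acts boundedly for $\|\cdot\|_{(k)}$. For the new function, and for $x,x'\in[w]$, the difference $\tau(ix)-\tau(ix')$ equals $\Delta_w(a(i)i,\,a(w_0);x,x')$. Together with \eqref{mono}, this gives
\begin{equation}\label{tau}
|\tau(a_jx)-\tau(a_jx')|\le\theta^{j-1}N(w),\qquad x,x'\in[w],\quad j\ge1 .
\end{equation}

\subsection{Jets}
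Fix $r_1\ge1$ with $\theta^{r_1}\le\Lambda^{-4}$, and put $r=r_1+r_0+1$. We denote by $|j^{r_1}g(y)|$ the largest norm at $y$ of a derivative of $g$ of order at most $r_1$.

\begin{lem}\label{LY}
Let $X:\B\to\B$ satisfy $|D^jX|\le C_j\theta^m$ for $1\le j\le r$, and let $A$ be a matrix function bounded in $C^r$. There is $C_*\ge1$, independent of $m$, such that for every $y\in X(\B)$,
\[
\|A\,(g\circ X)\|_{C^r}\le C_*\min\big(\|g\|_{C^r},\ |j^{r_1}g(y)|+\theta^{r_1m}\|g\|_{C^r}\big).
\]
The same holds with $A$ on the right.
\end{lem}

\begin{proof}
The first bound is the chain rule. For the second, write $g$ as its Taylor polynomial of degree $r_1$ at $y$ plus a remainder $\tilde g$. The polynomial contributes $O(|j^{r_1}g(y)|)$. Since $X(\B)$ has diameter $O(\theta^m)$, we have $|D^j\tilde g|\le C\theta^{m\max(r_1+1-j,0)}\|g\|_{C^r}$ on it. In a derivative of $\tilde g\circ X$, the term $D^j\tilde g$ is multiplied by $j$ derivatives of $X$, each of size $O(\theta^m)$. Every term is thus $O(\theta^{m(r_1+1)}\|g\|_{C^r})$.
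\end{proof}

An \emph{unstable slice} is the set of coordinates $q_0$ of the orbits whose letters are prescribed up to some time $m\ge0$. A \emph{stable slice} is the set of coordinates $p_0$ of the orbits whose letters are prescribed from some time $-m\le0$ on. The rectangles are proper, so every slice contains the image of a nonempty open subset of some $K\cap W$.

\begin{lem}\label{nd}
\begin{enumerate}
\item If $g\in C^{r_0+j}(\B)$ is constant on a slice, its derivatives of orders $1,\dots,j+1$ vanish on that slice.
\item Given $m$ and $c>0$, there are $n_1$ and $c'>0$ with the following property. Let $|w|\ge n_1$, let $w'$ extend $w$ by $m$ letters on the right, and let $p\in\B$. Let $\cK$ be the set of coordinates $q_{|w|}$ of the orbits with itinerary in $[w']$ and $p_0=p$. If $\|g\|_{C^r}\le1$ and $|j^{r_1}g|\ge c$ somewhere on $\cK$, then $|g|\ge c'$ somewhere on $\cK$. The same is true when $\cK$ is a stable slice prescribed from time $-m$ on.
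\end{enumerate}
\end{lem}

\begin{proof}
(1) If a component of $g$ had nonzero differential at a point of the slice, a smaller slice would lie in a $C^{r_0}$ hypersurface. This contradicts (ND). Repeat the argument with the derivatives of $g$.

(2) Otherwise we find $g_i,w_i,p_i$ with $|w_i|\to\infty$ and $\sup_{\cK_i}|g_i|\to0$. Along a subsequence, $g_i\to g$ in $C^{r-1}$, and the words $w_i'$, aligned at their right ends, converge to a left-infinite word. The sets $\cK_i$ then converge to an unstable slice in the Hausdorff distance. The function $g$ vanishes on this slice but its $r_1$-jet does not, contradicting (1). The stable case is the same.
\end{proof}

\section{Recurrence of bounded distortion}\label{regular}

\subsection{Two distortion ratios}
Let $x\in\Sigma$, $s<t$, and $w=x[s,t]=x_s\dots x_t$. For $p\in\B$, let $q_t(p)$ be the coordinate at time $t$ of the orbit with itinerary $x[s,\infty)$ and datum $p$ at time $s$. Thus $q_t(p_s)=q_t$. Put
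\[
\beta_{s,t}(p)=B_w(p,q_t(p)),
\]
and define
\begin{align*}
\Phi^+(s,t)&=\sup_p\|B_w(p,\cdot)\|_{C^r},& G^+(s,t)&=\sup_p|\beta_{s,t}(p)|,\\
\Phi^-(s,t)&=\|\beta_{s,t}\|_{C^r},& G^-(s,t)&=|\beta_{s,t}(p_s)|=|B_w(p_s,q_t)| .
\end{align*}
The \emph{distortion ratios} are $R^\pm=\Phi^\pm/G^\pm\ge1$. Note that $\Phi^+(s,t)$ depends only on $x[s,t]$, and $\Phi^-(s,t)$ only on $x[s,\infty)$.

When $t$ increases, each function $B_w(p,\cdot)$ changes according to \eqref{right}. When $s$ decreases, \eqref{left} gives
\[
\beta_{s-m,t}(p)=A(p)\,\beta_{s,t}(\hat Y(p)).
\]
Here $\hat Y$ maps the $p$-coordinate at time $s-m$ to the one at time $s$, along orbits with itinerary $x[s-m,\infty)$. It is a composition of $m$ maps with first derivative at most $\theta$ and bounded higher derivatives. The matrix $A$ is bounded in $C^r$, and $|A^{-1}|\le\Lambda^m$. Lemma \ref{LY} therefore applies in both directions, and
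\begin{equation}\label{step}
\begin{aligned}
\Phi^+(s,t+m)&\le C_*\Phi^+(s,t),& G^+(s,t+m)&\ge\Lambda^{-m}G^+(s,t),\\
\Phi^-(s-m,t)&\le C_*\Phi^-(s,t),& G^-(s-m,t)&\ge\Lambda^{-m}G^-(s,t).
\end{aligned}
\end{equation}

\begin{prop}\label{good}
For every $R$ there are $c(R)>0$ and $n(R)$ such that, if $t-s\ge n(R)$ and $R^\pm(s,t)\le R$, then $w=x[s,t]$ satisfies
\[
G^-(s,t)\le N(w)\le C_0R^2\,G^-(s,t),\qquad D(w)\ge c(R)\,N(w).
\]
\end{prop}

\begin{proof}
With $N_0=\sup|B_w|$, the first claim follows from
\begin{equation}\label{chain}
N_0\le\Phi^+\le RG^+\le R\Phi^-\le R^2G^-\le R^2N_0 .
\end{equation}
Suppose the second fails along a sequence with $t-s\to\infty$ and $D(w)/N_0\to0$. By \eqref{chain}, the functions $\partial_q\Xi_w/N_0$ are bounded in $C^r$ with respect to $q$, and uniformly Lipschitz in $p$. The functions $\beta_{s,t}/N_0$ are bounded in $C^r$. Pass to a subsequence such that:
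\begin{itemize}
\item $\Xi_w/N_0\to\Xi$ and $\partial_q\Xi_w/N_0\to\partial_q\Xi$ uniformly, with $\Xi(p,\cdot)\in C^r$;
\item $\beta_{s,t}/N_0\to\beta$ in $C^{r-1}$;
\item $\sigma^sx$ and $\sigma^tx$ converge in $\Sigma$, so that $p_s\to p_*$ and $q_t\to q_*$.
\end{itemize}
Let $\cK^s\ni p_*$ be the stable slice defined by the future of $\lim\sigma^sx$. Let $\cK^u\ni q_*$ be the unstable slice defined by the past of $\lim\sigma^tx$.

By Lemma \ref{temporal}, for all $y,y'\in\cK^s$ the function $\Xi(y,\cdot)-\Xi(y',\cdot)$ is constant on $\cK^u$. By Lemma \ref{nd}(1), its gradient vanishes at $q_*$. Thus $u(p)=\partial_q\Xi(p,q_*)$ is constant on $\cK^s$.

The function $u$ is the uniform limit of $\partial_q\Xi_w(p,q_t)/N_0$, whose $p$-derivative is $B_w(p,q_t)^{\mathsf T}/N_0$. Since $|q_t(p)-q_t|=O(2^{-(t-s)})$ and $\Phi^+\le R^2N_0$, this derivative converges uniformly to $\beta^{\mathsf T}$. So $u\in C^r$ and $du=\beta^{\mathsf T}$. Lemma \ref{nd}(1) gives $\beta(p_*)=0$. But $|\beta(p_*)|\ge R^{-2}$ by \eqref{chain}.
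\end{proof}

\subsection{Large distortion is unlikely}

\begin{lem}\label{tail}
There are $R_0,n_1,\ell_0,c_0>0$, events $\cE^+(s,t',t)$ depending only on $x[s,t]$, and events $\cE^-(s,s',t)$ depending only on $x[s,\infty)$, with the following properties for every $\ell\ge\ell_0$.
\begin{enumerate}
\item If $t-t'\ge\ell_0$, respectively $s'-s\ge\ell_0$, then
\[
\mu\big(\cE^+(s,t',t)\mid x(-\infty,t']\big)\le e^{-c_0(t-t')},\qquad
\mu\big(\cE^-(s,s',t)\mid x[s',\infty)\big)\le e^{-c_0(s'-s)} .
\]
\item Let $t-s\ge n_1$. If $R^+(s,t)>C_*R_0\Lambda^\ell$, then $\cE^+(s,t',t)$ occurs for some $t'\in(s,t-\ell)$. If $R^-(s,t)>C_*R_0\Lambda^\ell$, then $\cE^-(s,s',t)$ occurs for some $s'\in(s+\ell,t)$.
\end{enumerate}
\end{lem}

\begin{proof}
We treat $R^+$ first. Fix $s$ and omit it from the notation. Choose $m$ with $\Lambda^m\ge2C_*$. Call a block $[t,t+m]$ \emph{slow} if
\[
\Phi^+(t+m)\ge\Lambda^{-3m}\Phi^+(t).
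\]
This depends only on $x[s,t+m]$. Let $n_1,c'$ be given by Lemma \ref{nd}(2) for this $m$ and $c=\frac12\Lambda^{-4m}$.

\smallskip
\emph{Step 1: after a slow block, a word of bounded length restores bounded distortion.}
Let $[t,t+m]$ be slow, with $t-s\ge n_1$, and let $w=x[s,t]$. Apply Lemma \ref{LY} to \eqref{right} for each $p$, with $y=q_t(p)$. Since $\theta^{r_1}\le\Lambda^{-4}$, we get
\[
\sup_p\big|j^{r_1}B_w(p,\cdot)\big(q_t(p)\big)\big|\ge\big(C_*^{-1}\Lambda^{-3m}-\Lambda^{-4m}\big)\Phi^+(t)\ge\Lambda^{-4m}\Phi^+(t).
\]
By Lemma \ref{nd}(2), there are $p\in\B$ and a continuation of $x[s,t+m]$ for which
\[
|B_w(p,q_t(p))|\ge c'\,\Phi^+(t).
\]
Choose one such pair as a function of $x[s,t+m]$.

The function $B_w(p,\cdot)$ has Lipschitz constant $O(\Phi^+(t))$. So there is a constant $m_1$ such that $G^+(t)\ge\frac12c'\Phi^+(t)$ whenever the $m_1$ letters following $x_{t+m}$ are those of the chosen continuation. We call these letters the \emph{reset word} of the block. If the reset word occurs, \eqref{step} gives
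\[
R^+(t+m+m_1)\le R_0:=2C_*\Lambda^{m+m_1}/c' .
\]
We increase $R_0$ so that also $R^\pm(s,s+n_1)\le R_0$ for every $x$. This is possible by Lemma \ref{comp}.

\smallskip
\emph{Step 2: slow blocks are frequent.}
Suppose that $R^+(t')\le R_0$. Consider $j$ consecutive blocks starting at $t'$, of which $j'$ are not slow. By \eqref{step},
\[
R_0^{-1}\Lambda^{-mj}\Phi^+(t')\le G^+(t'+jm)\le\Phi^+(t'+jm)\le C_*^{\,j}\Lambda^{-3mj'}\Phi^+(t').
\]
Hence $\Lambda^{3mj'}\le R_0\Lambda^{2mj}$. For $j$ larger than a constant, $j'\le\frac34j$.

\smallskip
\emph{Step 3: the events.}
For $s+n_1\le t'<t$, consider the blocks $[t'+im,t'+(i+1)m]$, $i\ge0$, contained in $[t',t]$. Let $\cE^+(s,t',t)$ be the event that at least a quarter of them are slow, and that no slow one is followed by its reset word inside $[t',t]$. For other values of $t'$, let the event be empty.

Reveal the letters from left to right. At the end of a slow block, test for its reset word, unless an earlier test is still in progress. By (G1), each test succeeds with conditional probability at least $e^{-Cm_1}$. On $\cE^+$, at least $c(t-t')$ tests are completed by time $t$, provided $t-t'$ is large, and all of them fail. This gives (1).

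For (2), let $t'$ be the last time in $[s+n_1,t]$ with $R^+(t')\le R_0$. By \eqref{step}, $R^+(t)\le C_*\Lambda^{t-t'}R_0$, so $t-t'>\ell$. By Step 2, a quarter of the blocks are slow. By Step 1 and the maximality of $t'$, no reset word occurs. Thus $\cE^+(s,t',t)$ holds.

\smallskip
For $R^-$, fix $t$ and let $s$ decrease. The family $B_w(p,\cdot)$ is replaced by the single function $\beta_{s,t}$, the point $q_t(p)$ by $p_s$, and the map $X$ by $\hat Y$. Slowness of $[s-m,s]$ and its reset word now depend on $x[s-m,\infty)$. The three steps are unchanged, using the stable case of Lemma \ref{nd}(2), and (G1) in reversed time.
\end{proof}

\subsection{Words at level $1/k$}
Given $c_1>0$, call a word $w$ \emph{good} at frequency $k$ if
\[
c_1\le kD(w)\le kN(w)\le1 .
\]

\begin{prop}\label{rec}
There are $c_1,C>0$ and an integer $\ell$ such that the following holds for all large $k$ and all integers $s_0\ge0$, $I\ge1$. Outside a set of $\mu$-measure at most $C2^{-I}\log k$, there are at least $I/2$ distinct times $t$ such that $x[s,t]$ is good for some $s\in[s_0,s_0+\ell I)$.
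\end{prop}

\begin{proof}
Let $\ell\ge\ell_0$ be large, to be fixed below. Put $R=C_*R_0\Lambda^\ell$ and $\kappa=(C_0R^2k)^{-1}$. For $0\le i<I$, let $s_i=s_0+i\ell$, and let $t_i$ be the first $t>s_i$ with $G^-(s_i,t)\le\kappa$.

By Lemma \ref{comp}, adding one letter at either end multiplies $G^-$ by a factor in $[\Lambda^{-1},\theta]$. Hence, for large $k$,
\[
\kappa/\Lambda<G^-(s_i,t_i)\le\kappa,\qquad c\log k\le t_i-s_i\le C\log k,\qquad c_2\ell\le t_{i+1}-t_i\le C_2\ell ,
\]
with $c_2,C_2>0$ independent of $\ell$. In particular, there are at most $C(C_2\ell)^I\log k$ possible sequences $(t_i)$.

If $R^\pm(s_i,t_i)\le R$, Proposition \ref{good} shows that $x[s_i,t_i]$ is good, with $c_1=c(R)/(\Lambda C_0R^2)$. So it suffices to bound, for each sign, the probability that $R^\pm(s_i,t_i)>R$ for at least $I/4$ indices. Call such indices bad.

Consider the sign $+$. Take the largest bad $i$. Lemma \ref{tail}(2) gives a window $[t',t_i]$ of length $n>\ell$ for which $\cE^+(s_i,t',t_i)$ occurs. Discard the indices $i'\le i$ with $t_{i'}>t'$. There are at most $(1+c_2^{-1})n/\ell$ of them. Repeat with the remaining bad indices. This produces windows with disjoint interiors, whose lengths $n^{(1)},n^{(2)},\dots$ exceed $\ell$ and have sum at least $c_3\ell I$. The constant $c_3>0$ does not depend on $\ell$.

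Now fix the sequence $(t_i)$, the set of selected indices and the lengths. The event attached to a window depends only on letters up to its right end. Applying Lemma \ref{tail}(1) successively, all these events occur together with probability at most $\exp(-c_0\sum_jn^{(j)})$. For large $\ell$ we have $\sum_{n>\ell}e^{-c_0n/2}\le1$. Summing over the lengths, the $2^I$ sets of indices and the sequences $(t_i)$ gives the bound
\[
C\log k\,\big(2C_2\ell\,e^{-c_0c_3\ell/2}\big)^I .
\]
We fix $\ell$ so that the bracket is at most $\frac12$.

For the sign $-$, start from the smallest bad $i$ and use the windows $[s_i,s']$. The event attached to a window now depends only on letters from its left end on, and we condition in the opposite order. The count is the same.
\end{proof}

\section{Cancellation and end of the proof}\label{cancel}

By complex conjugation we may assume that $k>0$. Fix a large $k$ and a function $g$ with $\|g\|_{(k)}\le1$, and put $g_s=\cL_{f+ik\tau}^s\,g$. We write $o(1)$ for quantities which tend to $0$ as $k\to\infty$, uniformly in everything else. Note that $kN(w)\le1$ forces $|w|\ge c\log k$.

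We shall choose an integer $n_*$ and small constants $\epsilon,\gamma,\eta$, in this order and independently of $k$ and $g$.

\subsection{Majorants}
The \emph{cell} of $x\in\Sigma^+$ is the cylinder of its shortest prefix $w$ with $kN(w)\le\epsilon$. The cells partition $\Sigma^+$. Fix $m_2$ with $\theta^{m_2}\le\epsilon$.

We construct below unions of cells $\cV_s$, and set
\[
\psi_s=1-\eta\mathbf 1_{\cV_s},\qquad H_0=1,\qquad H_s=\psi_s\,\cL H_{s-1}.
\]
For any choice of the $\cV_s$,
\begin{equation}\label{H}
H_s\ge(1-\eta)^j\cL^jH_{s-j}\qquad(0\le j\le s).
\end{equation}
Our aim is to keep $|g_s|^2\le H_s$. Let $s_*=\lceil4\log k/|\log\vartheta|\rceil$.

\begin{lem}\label{osc}
Let $\eta$ be small, depending on $\epsilon$, and let $k$ be large. Let $kN(w)\le1$ and $x,x'\in[w]$. Then $H_s(x')\le2H_s(x)$ for all $s$. If $s\ge s_*$ and $|g_j|^2\le H_j$ for all $j<s$, then
\[
|g_s(x)-g_s(x')|\le C\big(kN(w)+o(1)\big)H_s(x)^{1/2},
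\]
where $C$ is independent of $\epsilon$ and $\eta$.
\end{lem}

\begin{proof}
Unrolling the definition gives
\[
H_s(x)=\sum_a e^{f_s(ax)}\prod_{j=0}^{s-1}\psi_{s-j}(a_jx),
\]
where $a$ runs over the admissible strings of $s$ letters. For $j\ge m_2$, the points $a_jx$ and $a_jx'$ lie in the same cell, by \eqref{mono}. Also $f_s(ax)-f_s(ax')=O(\vartheta^{|w|})$. Hence $H_s(x')/H_s(x)\le(1-\eta)^{-m_2}(1+o(1))\le2$.

Let $\omega=e^{f+ik\tau}$. Summing over letters $i$, we have
\[
g_s(x)-g_s(x')=\sum_i\big(\omega(ix)-\omega(ix')\big)g_{s-1}(ix')+\sum_i\omega(ix)\big(g_{s-1}(ix)-g_{s-1}(ix')\big).
\]
Iterate this identity. Using \eqref{tau} and the first part of the lemma, we get
\[
|g_s(x)-g_s(x')|\le C\sum_{j=0}^{s-1}\big(\theta^jkN(w)+\vartheta^{|w|+j}\big)\,\cL^{j+1}\big(H_{s-j-1}^{1/2}\big)(x)+k\vartheta^s .
\]
By the Cauchy--Schwarz inequality and \eqref{H},
\[
\cL^{j+1}(H_{s-j-1}^{1/2})\le(1-\eta)^{-(j+1)/2}H_s^{1/2}.
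\]
If $1-\eta\ge\max(\theta,\vartheta)$, the sum over $j$ is bounded as required. Finally $H_s\ge(1-\eta)^s\ge\vartheta^s$, so $k\vartheta^s\le k^{-1}H_s^{1/2}$ for $s\ge s_*$.
\end{proof}

\subsection{Cancellation on a good word}

\begin{lem}\label{gain}
The constants $n_*,\epsilon,\gamma$ can be chosen so that the following holds for small $\eta$ and large $k$. Let $s\ge s_0:=s_*+n_*$, and assume that $|g_j|^2\le H_j$ for all $j<s$. For every good word $w$ there is a cell $\mathcal C_s(w)\subset[w]$, defined by at most $m_2$ further letters, on which
\[
|g_s|^2\le(1-\gamma)\,\bar H,\qquad\text{where }\bar H=\cL^{n_*}H_{s-n_*}.
\]
\end{lem}

\begin{proof}
Choose $a,a',x,x'$ with $|\Delta_w(a,a';x,x')|=D(w)$. Let $u=a_{n_*}$ and $u'=a'_{n_*}$. Let $\mathcal C,\mathcal C'$ be the cells of $x,x'$. If $\epsilon<c_1$, then by \eqref{mono} they are obtained by adding at most $m_2$ letters to $w$.

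For $y\in\mathcal C$ and $y'\in\mathcal C'$, put
\[
\Theta=k\big[\tau_{n_*}(uy)-\tau_{n_*}(uy')-\tau_{n_*}(u'y)+\tau_{n_*}(u'y')\big].
\]
By \eqref{tau}, $|\Theta-k\Delta_w(a,a';x,x')|\le3\theta^{n_*}+6\epsilon$. So for $n_*$ large and $\epsilon$ small,
\begin{equation}\label{Theta}
c_1/2\le|\Theta|\le2 .
\end{equation}

Suppose that the conclusion fails at some $y\in\mathcal C$ and at some $y'\in\mathcal C'$. Write $g_s(y)=\sum_v\pi_v\zeta_v(y)$, where $v$ runs over the admissible strings of $n_*$ letters and
\[
\pi_v=e^{f_{n_*}(vy)},\qquad \zeta_v(y)=e^{ik\tau_{n_*}(vy)}g_{s-n_*}(vy).
\]
The weights $\pi_v$ sum to $1$ and are at least $\pi_0=e^{-n_*\|f\|_\infty}$. We have the identity
\[
\bar H(y)-|g_s(y)|^2=\sum_v\pi_v\big(H_{s-n_*}(vy)-|\zeta_v(y)|^2\big)+\sum_v\pi_v|\zeta_v(y)-g_s(y)|^2 .
\]
Every term on the right is nonnegative, and the left side is less than $\gamma\bar H(y)$. With $\gamma'=(\gamma/\pi_0)^{1/2}$ small, it follows that for every $v$,
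\[
\zeta_v(y)=(1+O(\gamma'))\,g_s(y)\ne0,\qquad H_{s-n_*}(vy)\le2|g_{s-n_*}(vy)|^2 .
\]
The same holds at $y'$. In particular,
\[
\frac{\zeta_u(y)\,\zeta_{u'}(y')}{\zeta_u(y')\,\zeta_{u'}(y)}=1+O(\gamma').
\]

On the other hand, $kN(vw)\le\theta^{n_*}$. Lemma \ref{osc}, applied at time $s-n_*$, therefore gives
\[
\frac{g_{s-n_*}(vy')}{g_{s-n_*}(vy)}=1+O(\theta^{n_*})+o(1).
\]
Comparing the last two formulas, we obtain $e^{i\Theta}=1+O(\gamma'+\theta^{n_*})+o(1)$. The implied constant does not depend on $n_*,\epsilon,\gamma,\eta$. Taking $n_*$ large and then $\gamma$ small contradicts \eqref{Theta}.
\end{proof}

We now fix $\eta$ small enough for Lemma \ref{osc}, and such that $(1-\eta)^{n_*}\ge1-\gamma$. Define inductively $\cV_s=\emptyset$ for $s<s_0$, and
\[
\cV_s=\bigcup_{w\text{ good}}\mathcal C_s(w)\qquad(s\ge s_0).
\]
Outside $\cV_s$, we have $|g_s|^2\le\cL|g_{s-1}|^2\le\cL H_{s-1}=H_s$. On $\cV_s$, Lemma \ref{gain} and \eqref{H} give $|g_s|^2\le(1-\eta)^{n_*}\bar H\le H_s$. Thus $|g_s|^2\le H_s$ for all $s$.

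\subsection{End of the proof of Theorem \ref{1}}

\emph{Step 1: the $L^2$ bound.}
Let $I=\lceil\log k\rceil$ and $n=s_0+\ell I=O(\log k)$. Since $\cL^*\mu=\mu$,
\[
\int|g_n|^2d\mu\le\int H_n\,d\mu=\int\prod_{s=1}^n\psi_s(\sigma^sx)\,d\mu(x).
\]

Reveal the letters of $x$ from left to right. Suppose that at time $t$ no test is in progress, and that $x[s,t]$ is good for some $s\in[s_0,n]$. Take the least such $s$, and test whether $\sigma^sx\in\mathcal C_s(x[s,t])$. This is decided by the next $m_2$ letters. By (G1), the test succeeds with conditional probability at least $e^{-Cm_2}$.

By Proposition \ref{rec}, at least $I/(2m_2+2)$ tests take place, outside a set of measure $C2^{-I}\log k$. By Chernoff's bound for adapted trials, a fixed proportion of the first $\lceil I/(2m_2+2)\rceil$ tests succeed, outside a further set of measure $e^{-cI}$.

By \eqref{mono}, a given $s$ is the beginning of a bounded number of good words $x[s,t]$. So outside the two exceptional sets, $\psi_s(\sigma^sx)=1-\eta$ for at least $cI$ values of $s$. We conclude that, for some $b>0$ and all large $k$,
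\[
\int|g_n|\,d\mu\le k^{-b}.
\]

\smallskip
\emph{Step 2: the H\"older bound.}
By (G3), $|g_n|_\vartheta\le Ck$. Take $j=\lceil C'\log k\rceil$ with $C'$ large. Then (G2) gives
\[
\|g_{n+j}\|_\infty\le\|\cL^j|g_n|\|_\infty\le k^{-b}+Ck\rho_0^j\le2k^{-b}.
\]
A further application of (G3) gives $\|g_{n+2j}\|_{(k)}\le Ck^{-b}$. Also by (G3), the powers of $\cL_{f+ik\tau}$ are uniformly bounded for $\|\cdot\|_{(k)}$. Hence there is $C_3$ such that, with $n_k=\lceil C_3\log k\rceil$,
\[
\|\cL_{f+ik'\tau}^{\,n_k}\|_{(k)}\le Ck^{-b}\qquad\text{whenever }|k'-k|\le1 .
\]

\smallskip
\emph{Step 3: leaving the imaginary axis.}
The function $z\mapsto\log\|\cL_{f+z\tau}^{\,n_k}\|_{(k)}$ is subharmonic. It is at most $C\log k$ on the disc $|z-ik|\le1$, by (G3), and at most $C-b\log k$ on the vertical diameter. Apply the two-constants theorem in each half-disc. This gives $\delta>0$, independent of $k$, such that
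\[
\|\cL_{f+z\tau}^{\,n_k}\|_{(k)}\le k^{-b/2}\qquad\text{for }\im z=k,\ |\re z|\le\delta,\ k\text{ large}.
\]

Finally, let $b'=\frac12\min(b,\varepsilon)$. Write an arbitrary exponent $n$ as a multiple of $n_k$ plus a remainder, and use (G3) for the remainder. We obtain
\[
\|\cL_{f+z\tau}^{\,n}\|_{(k)}\le Ce^{C\delta n_k}\,k^{-b'\lfloor n/n_k\rfloor}\le C\,k^{2CC_3\delta+b'}\,e^{-b'n/(2C_3)} .
\]
After decreasing $\delta$, the exponent of $k$ is at most $\varepsilon$. This proves Theorem \ref{1}. \qed

\appendix
\section{Condition (ND) for convex obstacles}\label{app}

Let $F$ be the square of the billiard map. Let $\rho_*$ be its fixed point corresponding to the ray which bounces between $\cO_1$ and $\cO_2$, with unstable eigenvalues $\lambda_1,\dots,\lambda_d>1$. If the $\lambda_i$ are multiplicatively independent, Sternberg's theorem \cite{Ste57} gives smooth coordinates $q$ on the local unstable manifold $W^u(\rho_*)$ in which $F$ is the diagonal map with entries $\lambda_i$.

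\begin{prop}
Assume that the $\lambda_i$ are multiplicatively independent, and that some trapped point $q^0\in W^u(\rho_*)$ has all its coordinates nonzero. Then \textup{(ND)} holds. These assumptions are satisfied by a $C^\infty$-dense set of configurations.
\end{prop}

\begin{proof}
By time reversal it suffices to consider unstable manifolds. Let $\lambda_+=\max\lambda_i$. In this proof, $\theta$ is a number in $(\max\lambda_i^{-1},1)$, the integer $r_1$ satisfies $\theta^{r_1}\le(4\lambda_+)^{-1}$, and $r=r_0=r_1+2$. Lemma \ref{LY} holds with these values.

Suppose that a $C^r$ function $g$ with $dg\ne0$ vanishes on a nonempty open subset of $K\cap W$. This subset contains a point $\rho$ with $F^n\rho\to\rho_*$. Extend $q$ to coordinates near $\rho_*$ in which the stable manifold of $\rho_*$ is $\{q=0\}$. For large $n$, parametrize $W^u(F^n\rho)$ by $q$ in a fixed small ball, and let $g_n=g\circ F^{-n}$ there. Then $g_{n+1}=g_n\circ X_n$, where $X_n(0)=0$ and $X_n\to X=\operatorname{diag}(\lambda_i^{-1})$ in $C^\infty$.

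The $r_1$-jets of $g_n$ at $0$ satisfy a linear recurrence whose matrices are invertible and converge to a diagonal matrix. Its entries are the distinct numbers $\lambda^{-\mathbf a}$, $1\le|\mathbf a|\le r_1$. By Poincar\'e's theorem on such recurrences \cite{MN90}, the direction of the jet converges to that of a monomial $q^{\mathbf a}$, and the ratio of consecutive norms tends to $\lambda^{-\mathbf a}$. The linear part of $g_n$ is at least $(\lambda_++o(1))^{-n}$, so $\lambda^{-\mathbf a}\ge\lambda_+^{-1}$.

Put $u_n=\|g_n\|_{C^r}/|j^{r_1}g_n(0)|$. For large $n$, Lemma \ref{LY} gives
\[
u_{n+m}\le C_*(2\lambda_+)^m(1+\theta^{r_1m}u_n)\le C_*(2\lambda_+)^m+C_*2^{-m}u_n .
\]
Taking $m$ large, we see that $u_n$ is bounded. A subsequence of the normalized $g_n$ therefore converges in $C^{r_1+1}$ to a function
\[
g_\infty=cq^{\mathbf a}+O(|q|^{r_1+1}),\qquad c\neq0 .
\]
By the local product structure, $g_\infty$ vanishes on $K\cap W^u(\rho_*)$ near $0$. But
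\[
g_\infty(X^nq^0)=c\,(q^0)^{\mathbf a}\,(\lambda^{-\mathbf a})^n+O(\theta^{n(r_1+1)}),
\]
which is nonzero for large $n$. This contradiction proves (ND).

We turn to density. Let $L$ be the distance between $\cO_1$ and $\cO_2$, and let $\mathsf S_1,\mathsf S_2$ be the second fundamental forms at the ends of the periodic ray. The transversal displacements of nearby rays satisfy the linearized equation
\[
y_{j-1}+y_{j+1}=2(I+L\mathsf S_j)y_j,
\]
where the index of $\mathsf S_j$ is taken modulo $2$. So the numbers $(\lambda_i+\lambda_i^{-1}+2)/4$ are the eigenvalues of $(I+L\mathsf S_1)(I+L\mathsf S_2)$. An arbitrarily small change of $\mathsf S_1$ makes the $\lambda_i$ multiplicatively independent.

Now fix $\cO_1,\cO_2$, and consider the homoclinic ray with itinerary $\dots1212\,3\,1212\dots$. Through each point $y$ near its reflection point on $\cO_3$ there passes one incoming ray of the unstable manifold of the periodic ray, and one outgoing ray of its stable manifold. These two families depend only on $\cO_1$ and $\cO_2$. The Gauss map of $\partial\cO_3$ is a diffeomorphism, so a small translation of $\cO_3$ makes it reflect the first ray into the second at $y$. Thus any nearby ray of the unstable manifold can be made homoclinic. We choose one whose coordinates are all nonzero.
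\end{proof}

\begin{thebibliography}{GLP13}

\bibitem[BD18]{BD18} J. Bourgain and S. Dyatlov, Spectral gaps without the pressure condition, \emph{Ann. of Math.} 187 (2018).

\bibitem[Bo73]{Bo73} R. Bowen, Symbolic dynamics for hyperbolic flows, \emph{Amer. J. Math.} 95 (1973).

\bibitem[Co25]{Co25} A. Cohen, Fractal uncertainty in higher dimensions, \emph{Ann. of Math.} 202 (2025).

\bibitem[Do98]{Do98} D. Dolgopyat, On decay of correlations in Anosov flows, \emph{Ann. of Math.} 147 (1998).

\bibitem[GLP13]{GLP13} P. Giulietti, C. Liverani and M. Pollicott, Anosov flows and dynamical zeta functions, \emph{Ann. of Math.} 178 (2013).

\bibitem[GS19]{GS19} S. Gou\"ezel and L. Stoyanov, Quantitative Pesin theory for Anosov diffeomorphisms and flows, \emph{Ergodic Theory Dynam. Systems} 39 (2019).

\bibitem[Ik88]{Ik88} M. Ikawa, Decay of solutions of the wave equation in the exterior of several convex bodies, \emph{Ann. Inst. Fourier} 38 (1988).

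\bibitem[JZZ26]{JZZ26} L. Jin, A. Zhang and H. Zhang, Anisotropic 2D FUP and quantum open baker's map, arXiv:2606.23160.

\bibitem[KH95]{KH95} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press, 1995.

\bibitem[Li04]{Li04} C. Liverani, On contact Anosov flows, \emph{Ann. of Math.} 159 (2004).

\bibitem[Ma69]{Ma69} G. A. Margulis, Applications of ergodic theory to the investigation of manifolds of negative curvature, \emph{Funct. Anal. Appl.} 3 (1969).

\bibitem[MN90]{MN90} A. M\'at\'e and P. Nevai, A generalization of Poincar\'e's theorem for recurrence equations, \emph{J. Approx. Theory} 63 (1990).

\bibitem[Mo91]{Mo91} T. Morita, The symbolic representation of billiards without boundary condition, \emph{Trans. Amer. Math. Soc.} 325 (1991).

\bibitem[Na05]{Na05} F. Naud, Expanding maps on Cantor sets and analytic continuation of zeta functions, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 38 (2005).

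\bibitem[NZ09]{NZ09} S. Nonnenmacher and M. Zworski, Quantum decay rates in chaotic scattering, \emph{Acta Math.} 203 (2009).

\bibitem[PP90]{PP90} W. Parry and M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).

\bibitem[PeS10]{PeS10} V. Petkov and L. Stoyanov, Analytic continuation of the resolvent of the Laplacian and the dynamical zeta function, \emph{Anal. PDE} 3 (2010).

\bibitem[PoS98]{PoS98} M. Pollicott and R. Sharp, Exponential error terms for growth functions on negatively curved surfaces, \emph{Amer. J. Math.} 120 (1998).

\bibitem[Ste57]{Ste57} S. Sternberg, Local contractions and a theorem of Poincar\'e, \emph{Amer. J. Math.} 79 (1957).

\bibitem[St01]{St01} L. Stoyanov, Spectrum of the Ruelle operator and exponential decay of correlations for open billiard flows, \emph{Amer. J. Math.} 123 (2001).

\bibitem[St11]{St11} L. Stoyanov, Spectra of Ruelle transfer operators for Axiom A flows, \emph{Nonlinearity} 24 (2011).

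\bibitem[St12]{St12} L. Stoyanov, Non-integrability of open billiard flows and Dolgopyat-type estimates, \emph{Ergodic Theory Dynam. Systems} 32 (2012).

\bibitem[St13]{St13} L. Stoyanov, Ruelle operators and decay of correlations for contact Anosov flows, \emph{C. R. Math. Acad. Sci. Paris} 351 (2013).

\bibitem[St23]{St23} L. Stoyanov, Spectral properties of Ruelle transfer operators for regular Gibbs measures and decay of correlations for contact Anosov flows, \emph{Mem. Amer. Math. Soc.} 283 (2023).

\bibitem[TZ23]{TZ23} M. Tsujii and Z. Zhang, Smooth mixing Anosov flows in dimension three are exponentially mixing, \emph{Ann. of Math.} 197 (2023).

\bibitem[Va22]{Va22} L. Vacossin, Spectral gap for obstacle scattering in dimension 2, arXiv:2201.08259.

\bibitem[Yo87]{Yo87} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987).

\end{thebibliography}

\end{document}
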